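\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\runinhead}[1]{\par\smallskip\noindent{\small\scshape #1}\enspace}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Axisymmetric Euler Blowup at a Logarithmic Distance from $C^{1,\frac13}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study three-dimensional axisymmetric Euler flows without swirl whose compactly supported initial vorticity has modulus of continuity $s^{1/3}(\log\frac1s)^\beta$. We construct one finite-energy datum that has this modulus for every $\beta>\frac13$ and blows up in finite time, with doubly exponential growth of the vorticity. We also prove global regularity for all data with $\beta\le\frac14$. For $\beta\le\frac13$, we show that a singularity requires the negative part of $u_r/r$ to be nonintegrable in time. Our singular solution has $u_r/r$ bounded below, so $\beta=\frac13$ is the exact threshold among flows with integrable radial compression. Without that condition, the range $\frac14<\beta\le\frac13$ remains open.
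\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the incompressible Euler equations on $\R^3$,
\[
\p_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \nabla\cdot u=0,\qquad u(\cdot,0)=u_0 .
\]
Suppose that $u_0$ is the Biot--Savart velocity of a vorticity $\omega_0\in C_c^\alpha$, $0<\alpha<1$. There is then a unique solution in $C^{1,\alpha}\cap L^2$ on a maximal interval $[0,T^*)$. By the Beale--Kato--Majda (BKM) criterion, $T^*<\infty$ only if $\int_0^{T^*}\|\omega\|_{L^\infty}dt=\infty$; see \cite{BKM} and \cite[Chapter 4]{MB}.

\subsection{Flows without swirl and the H\"older threshold}
All flows below are axisymmetric without swirl, so $u=u_re_r+u_ze_z$ and $\omega=\omega_\theta e_\theta$. The quotient $\omega_\theta/r$ is transported, and smooth flows are global \cite{UY}. Global regularity persists when $\omega_0/r\in L^{3,1}$ \cite{Dan}, which covers $\omega_0\in C_c^\alpha$ for $\alpha>\frac13$; see also \cite{SR}. Shao, Wei and Zhang \cite{SWZ} reached $\omega_0/r\in L^{3,\infty}$, and with it the endpoint $\alpha=\frac13$.

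\subsection{Known singular solutions}
Elgindi \cite{Elg} proved blowup for small $\alpha$, and C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} gave a multiscale construction in that regime. Each fixed $\alpha<\frac13$ is treated by Shkoller \cite{Shk} through a Lagrangian argument, and by Chen \cite{ChI,ChII} and Shao, Wei, Zhang and Zhang \cite{SWZZ} through self-similar profiles. The most regular singular datum known to us in this class is due to Bang and Cheskidov \cite{BC}. It is a sum of vortex rings and lies in every $C^\alpha$ with $\alpha<\frac13$. The recent constructions from smooth data \cite{OAI,ABC} lie outside this symmetry class.

\subsection{The gap at the endpoint}
These results fix the H\"older exponent, but they do not say how much worse than $s^{1/3}$ a modulus must be to allow blowup. On the small rings of \cite[Theorem 1.2]{BC}, the ratio $|\omega_0|/r^{1/3}$ exceeds $\exp((\log\frac1r)^{1-\epsilon})$ for every $\epsilon>0$. On the regular side, estimating each dyadic scale separately gives a double exponential bound at $C^{1/3}$ and fails for every factor $(\log\frac1s)^\beta$ with $\beta>0$. We show that the transition occurs at a positive power of the logarithm.

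\subsection{Key ideas}
The following account is formal. Put $k=\log\frac1{|x|}$.

\runinhead{(i) A strain built from many scales.}
The function $\operatorname{sgn}(z)(r^2|z|)^{-1/3}$ is invariant under the flow of $(r,-2z)$. Used as $-\omega_\theta/r$ with amplitude $A(k)$, it produces the strain $U(k)=\int_0^kA$ at scale $k$. This is much larger than the local vorticity, so the flow is nearly linear on each scale. A front carried along the axis reaches the origin in finite time if $\int^\infty dk/U<\infty$. The same homogeneity governs the tail of Chen's limiting one-dimensional profile \cite{ChI}. The dominance of outer scales is familiar from \cite{KS,Elg,CMZ,BC}.

\runinhead{(ii) The cost of feeding the strain.}
On its way to scale $k$, a particle near the axis has its value of $r^2z$ divided by about $U(k)$. The datum must therefore have size $r^{1/3}AU^{1/3}$. With $U$ slightly larger than $k$, this is the source of $\beta=\frac13$.

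\runinhead{(iii) The datum as an unknown.}
We prescribe the vorticity that each particle should carry when it leaves the axis, and we recover the datum by a fixed point argument. This replaces a stability analysis. Schauder's theorem is used in \cite{ChI,SWZZ} to find profiles; here it is applied to the whole evolution.

\runinhead{(iv) A bound for the square of the strain.}
The quantity $\frac12U^2=\int U\,dU$ is, up to errors, the rate of decrease of a weighted moment of $\omega_\theta/r$. This holds for either sign of the vorticity, and it improves on the scale-by-scale bound after integration in time. Other moments are used in \cite{CJ,BC} to prove lower bounds for one-signed vorticity.

\subsection{Main results}
Following \cite{Shk}, let $J(t)$ be the Jacobian of the meridional flow map at the origin. For flows that are odd in $z$, it satisfies $\dot J=\frac12J\,\p_zu_z(0,t)$.

\begin{theorem}[Blowup with a logarithmic loss]\label{thm:A}
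Let $\gamma>\frac43$. There is a compactly supported axisymmetric vorticity $\omega_0=\omega_{\theta,0}e_\theta$, smooth off the axis, with $\omega_{\theta,0}$ odd in $z$ and nonpositive for $z>0$, such that
\begin{equation}\label{eq:mod}
|\omega_0(x)-\omega_0(y)|\le C s^{1/3}\big(\log\tfrac1s\big)^{1/3}\big(\log\log\tfrac1s\big)^{\gamma},\qquad s=|x-y|\le e^{-3},
\end{equation}
and $T^*<\infty$. The solution satisfies $u_r/r\ge-C$ on $\R^3\times[0,T^*)$, and as $t\uparrow T^*$,
\[
\log\log\|\omega(t)\|_{L^\infty}\simeq\log\log\frac1{J(t)}\simeq\log\big(-\p_zu_z(0,t)\big)\simeq(T^*-t)^{-\frac4{3\gamma-4}} .
\]
\end{theorem}

A \emph{weight} is a nondecreasing function $L:\R\to[1,\infty)$, constant on $(-\infty,0]$, with $L(2k+2)\le CL(k)$. We write $\xi\in\M(L,M)$ if
\begin{equation}\label{eq:M}
\int_F|\xi|\,dx\le M|F|^{2/3}L\big(\log\tfrac1{|F|}\big)\qquad\text{whenever }0<|F|<\infty .
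\end{equation}
The regularity theorems assume only that
\begin{equation}\label{eq:H}
\omega_0\in C_c^\alpha\ \text{ for some }\alpha\in(0,1),\qquad \omega_{\theta,0}/r\in\M(L,M)\ \text{ for some }M .
\end{equation}
The case $L=1$ is $L^{3,\infty}$. Every compactly supported $\omega_0$ with modulus $s^{1/3}L(\log\frac1s)$ satisfies \eqref{eq:H}. Indeed, $\omega_0$ vanishes on the axis, so $|\omega_0|/r\le Cr^{-2/3}L(\log\frac1r)$, and one splits $F$ at $r=|F|^{1/2}$.

\begin{theorem}[Global regularity beyond $C^{1/3}$]\label{thm:B}
Assume \eqref{eq:H} and $\int_1^\infty k^{-3/4}L(k)^{-1}dk=\infty$. Then $T^*=\infty$. In particular, compactly supported vorticities with modulus $s^{1/3}(\log\frac1s)^\beta$ give global solutions when $\beta\le\frac14$. For $0\le\beta<\frac14$ these satisfy
\[
\|\omega(t)\|_{L^\infty}\le\exp\big(C(1+t)^{\frac4{1-4\beta}}\big).
\]
\end{theorem}

\begin{theorem}[Sharpness under integrable compression]\label{thm:C}
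Assume \eqref{eq:H} and $\int_1^\infty k^{-2/3}L(k)^{-1}dk=\infty$. If $T^*<\infty$, then $\int_0^{T^*}\|(u_r/r)_-\|_{L^\infty}dt=\infty$.
\end{theorem}

By Theorems \ref{thm:A} and \ref{thm:C}, blowup with integrable radial compression occurs for the modulus $s^{1/3}(\log\frac1s)^\beta$ \emph{if and only if} $\beta>\frac13$. We expect the same threshold for all flows, but for $\frac14<\beta\le\frac13$ we have not excluded singularities in which fluid returns toward the axis. The datum of Theorem \ref{thm:A} is not explicit, and we make no claim about its stability. The proofs use none of the blowup or global regularity results cited above.

Section \ref{sec:setting} contains the Biot--Savart estimates. Sections \ref{sec:X}--\ref{sec:blow} prove Theorem \ref{thm:A}, and Section \ref{sec:reg} proves the other two theorems.

\section{The Axisymmetric Setting and the Truncated Strain}\label{sec:setting}

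Put $\xi=-\omega_\theta/r$. The vorticity equation becomes $\p_t\xi+u\cdot\nabla\xi=0$, so \eqref{eq:M} is preserved in time. The velocity is
\[
u_r=r\p_z\Psi,\qquad u_z=-2\Psi-r\p_r\Psi,\qquad -\big(\p_r^2+\tfrac3r\p_r+\p_z^2\big)\Psi=\xi .
\]
The last operator is the Laplacian on $\R^5$. Integrating out two angles in its Newtonian potential gives, for $x=(r,0,z)$,
\[
\Psi(r,z)=\int_{\R^3}\Gamma(x,y)\xi(y)\,dy,\qquad \Gamma(x,y)=\frac{y_2^2}{4\pi|x-y|^3},\qquad |\nabla_{r,z}^m\Gamma|\le \frac{C_m}{|x-y|^{1+m}} .
\]
We use the logarithmic variables
\[
k=\log\frac1{|x|},\qquad n=\log\frac{|x|}r,\qquad \sigma=\log\frac r{|z|},\qquad j=\frac13\log\frac1{r^2|z|},
\]
which satisfy $0\le j-k\le\frac23|\sigma|+1$. We also set
\[
q=\frac{u_r}r=\p_z\Psi,\qquad g=-\frac{u_z}z-2q=2\Big(\frac\Psi z-\p_z\Psi\Big)+\frac rz\p_r\Psi .
\]
Along a trajectory with $r,z>0$,
\begin{equation}\label{eq:ode}
\tfrac d{dt}\log r=q,\qquad \tfrac d{dt}\log z=-2q-g,\qquad \dot\sigma=3q+g,\qquad 3\tfrac{d}{dt}j=g .
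\end{equation}
The azimuthal average of $\p_r\Gamma(0,\cdot)$ is zero, and that of $\p_z\Gamma(0,\cdot)$ is the kernel $K_W$ below. The \emph{truncated strain} is
\[
\U(k)=\int_{|y|>e^{-k}}K_W\,\xi\,dy,\qquad K_W(x)=\frac3{8\pi}\frac{r^2z}{|x|^5},\qquad |K_W|\le e^{-2n}|x|^{-2}.
\]

\begin{lemma}[Expansion about a point of the axis]\label{lem:BS}
Let $\xi\in\M(L,M)$ be axisymmetric and compactly supported, with $r\xi$ bounded. Put $\mathcal I(x)=\int_{|y|\le2|x|}|\xi(y)||x-y|^{-2}dy$. With $C$ depending only on $L$ and $M$,
\begin{align}
|\U(k')-\U(k)|&\le C(1+k'-k)L(k')\qquad(k\le k'),\label{eq:B1}\\
|\nabla\Psi(x)-\U(k)e_z|&\le C\big(L(k)+\mathcal I(x)\big)\le C(1+n)^CL(k),\label{eq:B2}\\
|u_z(x)-u_z(0)+2z\,\U(k)|&\le C|x|L(k),\label{eq:B3}\\
\int_k^{k+1}\mathcal I(e^{-s}\hat x)^{3/2}ds&\le CL(k)^{3/2}\qquad(|\hat x|=1).\label{eq:B4}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:BS}]
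Every ball of radius $\rho$ satisfies $\int_{B_\rho}|\xi|\le C\rho^2L(\log\frac1\rho)$, and $L(k+i)\le C(1+i)^CL(k)$ for $i\ge0$. Summing over dyadic shells gives \eqref{eq:B1}.

For $|y|>2|x|$, expand $\Gamma$ in $x$ about $0$. The remainder in $\nabla\Psi$ is at most $C|x|\int_{|y|>2|x|}|\xi||y|^{-3}dy\le CL(k)$. The other sources contribute at most $C\mathcal I(x)$, which proves the first inequality in \eqref{eq:B2}. In $\mathcal I$, the shells $|x-y|\simeq\rho\ge r/2$ contribute at most $C(1+n)L(k+n)$. If $\rho<r/2$, the ball $B(x,\rho)$ has about $r/\rho$ disjoint rotated copies. Applying \eqref{eq:M} to their union gives
\[
\rho^{-2}\int_{B(x,\rho)}|\xi|\le C(\rho/r)^{1/3}L(\log\tfrac1\rho).
\]
This is summable over dyadic $\rho$, and \eqref{eq:B2} follows. The same splitting gives $|\Psi(x)-\Psi(0)-z\,\U(k)|\le C|x|L(k)$. Since $r(1+n)^C\le C|x|$, we obtain \eqref{eq:B3}.

Finally, \eqref{eq:M} bounds the decreasing rearrangement by $\xi^*(s)\le Ms^{-1/3}L(\log\frac1s)$. Hence $f(y)=e^{-k}\xi(e^{-k}y)\one_{|y|\le2}$ has $\|f\|_{L^{5/2}}\le CL(k)$. Write $y'\in\R^2$ for the component of $y$ normal to $\hat x$. By Young's inequality along $\R\hat x$, the $L^{5/2}$ norm of $|f|*|\cdot|^{-2}$ on that line is at most
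\[
\pi\int_{|y'|\le2}|y'|^{-1}\|f(y',\cdot)\|_{L^{5/2}(\R)}dy'\le C\|f\|_{L^{5/2}} .
\]
This gives \eqref{eq:B4}.
\end{proof}

\section{An Admissible Set of Flows}\label{sec:X}

\subsection{The model}
Fix $\gamma>\frac43$. Put $\nu=\frac34\gamma>1$, $\delta=\frac1{200}$, and
\[
A(k)=\log^\nu(e+k_+),\qquad U(k)=\int_0^{k_+}A,\qquad L(k)=A(k)(1+U(k))^{1/3}.
\]
For $k\ge2$ we have $U\simeq kA$ and $L\simeq k^{1/3}\log^\gamma k$. Also $\int_1^\infty dk/U<\infty$. The front $S(t)$ and its lifespan are defined by
\[
\dot S=\tfrac18U(S),\qquad S(0)=S_0,\qquad T=8\int_{S_0}^\infty\frac{dk}{U(k)} .
\]
Thus $T\to0$ as $S_0\to\infty$. Let $\chi(s)=\min\{1,(2-s)_+\}$ and
\[
U_*(k,t)=\int_0^{k_+}A(s)\chi\big(s/S(t)\big)\,ds,\qquad \kappa=\min\{\max\{k,1\},S(t)\}.
\]
For $k\ge1$ we have $U(\kappa)\le U_*\le U(2\kappa)$ and $U_*\ge\chi(k/S)U(k)$. Finally, let
\[
h=c_h\operatorname{sgn}(z)(r^2|z|)^{-1/3}=c_h\operatorname{sgn}(z)e^j,\qquad\text{normalized by}\quad \int_{1/e<|y|<1}K_Wh\,dy=1 .
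\]

\begin{definition}[The admissible set]
Let $\X$ consist of the axisymmetric $\xi\in L^2(\R^3\times(0,T))$ that are odd in $z$, nonnegative for $z>0$, and satisfy the following for almost every $t$.
\begin{enumerate}[label=(X\arabic*)]
\item $\xi=0$ unless $10\le k\le4S(t)$.
\item $\xi(\cdot,t)\in\M(L,C_0)$.
\item $|\xi-A(k)\chi(k/S)h|\le C_0k^{-\delta}e^{3\delta|\sigma|}|h|$ wherever $k\ge10$ and $\sigma\le\frac35\log k$.
\item $r|\xi|\le e^{C_1S(t)}$.
\end{enumerate}
\end{definition}

The constants $C_0,k_1,M_1,C_1,k_2,S_0$ are chosen in this order, each sufficiently large. We write $C_\gamma$ and $O(\cdot)$ for constants that depend only on $\gamma$ and fixed cutoff functions. A constant $C$ may also depend on $C_0$. None of these depends on $\xi$, $t$ or the later constants.

The set $\X$ is convex, closed and bounded in $L^2$, so it is weakly compact and weakly metrizable. It contains the restriction of $A(k)\chi(k/S)h$ to $\{k\ge10,\ -\frac12\log k\le\sigma\le\log k\}$, since this function is bounded by $C_\gamma L(k)/|x|$.

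\subsection{The velocity of an admissible flow}
By symmetry we work in $z>0$.

\begin{lemma}[Velocity bounds]\label{lem:V}
Let $\xi\in\X$. For almost every $t$,
\begin{gather}
|q-U_*(k,t)|\le C\kappa^{1-\delta},\label{eq:V1}\\
|g|\le CA(\kappa)\ \text{ if }r\le z,\qquad |g|\le CL(\kappa)\,r/z\ \text{ if }r\ge z,\label{eq:V2}\\
|g-2A(k)\chi(k/S)|\le C\kappa^{-\delta}\ \text{ if }r=0.\label{eq:V3}
\end{gather}
If $x,x'$ lie in the cone $\{r\le z\}$ and $e^{-3}\le|x'|/|x|\le e^3$, then
\begin{equation}\label{eq:V4}
|q(x)-q(x')|+|g(x)-g(x')|\le CA(\kappa)\big(|x-x'|/|x|\big)^{1/11}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:V}]
\runinhead{Step 1: A local elliptic estimate.}
Regard
\[
Q=\{r\le z,\ e^{-3}\le|x|\le e^3\},\qquad Q'=\{r<2z,\ e^{-4}<|x|<e^4\}
\]
as subsets of $\R^5$. For odd axisymmetric $f$, put
\begin{gather*}
\|f\|_*=\|f\|_{L^{11/2}(Q')}+\int_{\R^3}\frac{|f(y)|\,dy}{(1+|y|)^3},\\
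\widetilde\Psi_f(x)=\int\Big[\Gamma(x,y)-\one_{|y|>1}\big(\Gamma(0,y)+x\cdot\nabla_x\Gamma(0,y)\big)\Big]f(y)\,dy .
\end{gather*}
Then $\|\widetilde\Psi_f\|_{C^{1,1/11}(Q)}\le C\|f\|_*$. For sources in $Q'$ this is the Calder\'on--Zygmund and Morrey estimate in $\R^5$. For the others it follows by differentiating the kernel.

The norm $\|e^{3\delta|\sigma|}h\|_*$ is finite, because $\frac{11}2(\frac23+3\delta)<4$. A change of variables gives $\widetilde\Psi_h(\ell x)/\ell=\widetilde\Psi_h(x)+z\log\frac1\ell$. Hence $\widetilde\Psi_h(0,z)=cz-z\log z$, and the associated $g$ equals $2$ on the axis.

\runinhead{Step 2: Closeness to the model on each scale.}
Fix $k$, and put $\ell=e^{-k}$ and $\xi^\ell(y)=\ell\xi(\ell y)$. We claim that
\begin{equation}\label{eq:close}
\|\xi^\ell-A(k)\chi(k/S)h\|_*\le C\kappa^{-\delta}.
\end{equation}
For bounded or negative $k$ this follows from (X1)--(X3). For $k\ge5S$, the function $\xi^\ell$ vanishes on $|y|<e^S$, and (X2) gives the bound $Ce^{-S}L(S)$.

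In the remaining range $\kappa\simeq k$. Consider the shells $|y|\simeq e^{-i}$, $i\in\mathbb Z$. By (X2), each contributes at most $Ce^{-|i|}L(k+|i|)$ to the weighted integral, which disposes of $|i|>k/2$. Let $|i|\le k/2$. Where (X3) applies, the difference in \eqref{eq:close} is at most $C(1+|i|)k^{-\delta}e^{3\delta|\sigma|}|h|$. This controls the $L^{11/2}$ norm and contributes $C(1+|i|)e^{-|i|}k^{-\delta}$ to the integral. The rest of the shell has relative volume at most $Ck^{-3/5}$. By (X2) it contributes at most $Ce^{-|i|}k^{-2/5}L(k)\le Ce^{-|i|}k^{-\delta}$. This proves \eqref{eq:close}.

\runinhead{Step 3: Conclusion.}
By \eqref{eq:close}, $|\U(k+s)-\U(k)-sA(k)\chi(k/S)|\le C\kappa^{-\delta}$ for $0\le s\le1$. Both $\U$ and $U_*$ vanish for $k\le0$ and are constant for $k\ge4S$. Summing gives $|\U-U_*|\le C\kappa^{1-\delta}$.

Oddness gives $\widetilde\Psi_{\xi^\ell}(x)=\Psi(\ell x)/\ell-z\,\U(k)$. The linear term does not affect $g$, so Step 1 and \eqref{eq:close} yield all the assertions in the cone.

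For $r\ge z$, \eqref{eq:B2} gives $|\nabla\Psi-\U(k)e_z|\le CL(k)$. When $k\ge5S$ only distant sources are present, and $L(k)$ may be replaced by $L(S)$. Since $\Psi/z$ is the average of $\p_z\Psi$ over the vertical segment from $(r,0)$ to $(r,z)$, the bounds \eqref{eq:V1} and \eqref{eq:V2} follow there too.
\end{proof}

Since $U(\kappa)\simeq\kappa A(\kappa)$, large choices of $k_1$ and $M_1$ give
\begin{equation}\label{eq:dom}
\begin{aligned}
&\tfrac12U(\kappa)\le q\le CU(\kappa),\quad\text{and}\quad |g|\le q/100\ \text{ if } r\le z, &&\text{for }k\ge k_1,\\
&|q|\le M_1,\qquad |g|\le M_1(1+r/z),\qquad |u|\le5M_1|x|, &&\text{for }k\le k_1 .
\end{aligned}
\end{equation}
In particular $q\ge-M_1$ everywhere. The last choice, that of $S_0$, makes $M_1T$ as small as we need.

By (X4), $u$ is bounded and log-Lipschitz, locally uniformly in $t<T$. It therefore has a unique volume-preserving flow $\phi$, which preserves the axis and the plane $z=0$.

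\section{The Initial Datum and Its Transport}\label{sec:datum}

Fix $\xi\in\X$. We use its flow to define a datum $\xi_0$, and we show that the same flow transports $\xi_0$ to an element of $\X$.

\subsection{The flow on the axis}
For $0<Z\le e^{-10}$, put
\[
K(Z,t)=-\log\phi_z(0,Z,t),\qquad G(Z,t)=\int_0^tg\big(\phi(0,Z,s),s\big)\,ds .
\]
By (X3), $\xi(\cdot,t)\not\equiv0$. Its sign and oddness then give $\Psi(0,z)>0$ for $z>0$. Hence $\dot K=2q+g>0$.

\begin{lemma}[Axis estimates]\label{lem:axis}
Fix $Z$, and let $t'\le t$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $1\le m\le5$ and $K(t')\ge mS(t')$, then $K(t)\ge mS(t)$, with strict inequality if $t'<t$.
\item $|\chi(K(t)/S(t))-\chi(K(t')/S(t'))|\le2\log(K(t)/K(t'))$.
\item If $K(t)\le5S(t)$, then $-1\le G(t)\le1+\log\frac{U(K(t))}{U(K(0))}$. If also $K(t')\ge k_1$, then $|G(t)-G(t')|\le C_\gamma\log(K(t)/K(t'))$.
\end{enumerate}
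\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:axis}]
When $K\ge S-1$, \eqref{eq:dom} gives $\dot K\ge\frac34U(S)=6\dot S$. This proves (a) and shows that $\chi(K/S)$ is nonincreasing. Part (b) follows because $S$ increases and $s\mapsto\chi(e^s)$ is nonincreasing and $2$-Lipschitz.

In (c) we have $K\le5S$ on $[0,t]$, by (a). While $K\ge k_1$, Lemma \ref{lem:V} gives
\[
|\dot K-2U_*|\le CK^{1-\delta},\qquad |\dot G-2A\chi|\le CK^{-\delta},
\]
and $U_*\ge\max\{\chi U(K),U(K/5)\}$. Therefore
\[
-CK^{-1-\delta}\le\frac{dG}{dK}\le\frac{U'(K)}{U(K)}+CK^{-1-\delta}.
\]
For large $k_1$, the error term is at most $1/K$ and its integral over $[k_1,\infty)$ is at most $\frac12$. The time spent in $K\le k_1$ changes $G$ by at most $M_1T\le\frac12$.
\end{proof}

\subsection{The datum}
For a label $Y=(R,Z)$ with $R>0$ and $0<Z\le e^{-10}$, define
\[
\tau(Y)=\sup\{t<T:\ K(Z,t)\le j(Y)\},\qquad a(Y)=\chi\Big(\frac{K(Z,\tau)}{S(\tau)}\Big)\,e^{G(Z,\tau)/3},
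\]
with $\sup\emptyset=0$. If $\tau=T$, then $K$ and $g$ stay bounded along the axis trajectory. In that case we take the limit as $t\uparrow T$, in which the factor $\chi$ equals $1$.

Call $Y'=(R',Z')=(Re^{s_1},Ze^{s_2R})$, with $s_1,s_2\in[0,1]$, a \emph{neighbor} of $Y$. Neighbors satisfy $j(Y)-1\le j(Y')\le j(Y)$. Let $\varrho$ be a smooth probability density supported in $[0,1]$. Let $\eta$ be a smooth radial cutoff with values in $[0,1]$, equal to $0$ for $k\le11$ and to $1$ for $k\ge12$. We set
\begin{equation}\label{eq:datum}
\xi_0(Y)=\eta(Y)A(j(Y))\,h(Y)\iint a(Y')\varrho(s_1)\varrho(s_2)\,ds_1ds_2,
\end{equation}
extend it oddly in $Z$, and put $\omega_0=-R\xi_0e_\theta$.

\begin{lemma}[Size and regularity of the datum]\label{lem:datum}
We have $\xi_0\in\M(L,C_\gamma)$ and $\|\omega_0\|_{L^\infty}\le C_\gamma e^{S_0}$. The field $\omega_0$ is smooth off the axis and satisfies \eqref{eq:mod}, with a constant depending on $S_0$.
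\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:datum}]
If $a(Y')\ne0$, Lemma \ref{lem:axis}(a) gives $K(Z',t)\le2S(t)$ up to time $\tau(Y')$. In particular $Z'\ge e^{-2S_0}$. Either $\tau(Y')=0$ or $K(Z',\tau(Y'))\le j(Y)$. With $y=\log\frac1Z$, Lemma \ref{lem:axis}(c) therefore gives
\begin{equation}\label{eq:major}
0\le\xi_0\le C_\gamma A(j)e^j\Big(1+\frac{U(j)}{U(y)}\Big)^{1/3}\one_{\{11\le y\le\min(3j,\,2S_0+1)\}} .
\end{equation}

The volume element is $3\pi e^{-3j}dj\,dy$. Let $\lambda=e^m\ge e$. The part of the support where $j>m$ has volume $O(m\lambda^{-3})$. On the part where $j\le m$, we replace $A(j)$ and $U(j)$ in \eqref{eq:major} by $A(m)$ and $U(m)$, and we integrate first in $j$. Since $\int_1^\infty dy/U<\infty$,
\[
|\{\xi_0>\lambda\}|\le C_\gamma\lambda^{-3}A(m)^3\big(m+U(m)\big)\le C_\gamma\lambda^{-3}L(\log\lambda)^3 .
\]
Splitting $\int_F|\xi_0|$ at the height $|F|^{-1/3}L(\log\frac1{|F|})$ gives \eqref{eq:M}.

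On the support, $e^{-2S_0-1}\le Z\le1$ and $j\le\log\frac1R+S_0+1$. Thus \eqref{eq:major} gives the $L^\infty$ bound. In \eqref{eq:datum}, change variables to $(R',Z')$ and let derivatives fall on $\varrho$. Each first derivative costs at most a constant times $1/R$, so
\[
|\omega_0|+R|\nabla\omega_0|\le C(S_0)R^{1/3}L(\log\tfrac1R).
\]
For two points at distance $s$, use the gradient bound if $s$ is less than half the larger of their radii, and the size bound otherwise. This gives \eqref{eq:mod}.
\end{proof}

\subsection{Trajectories near the axis}

\begin{lemma}[Comparison with the axis]\label{lem:comp}
Let $|Y|\le e^{-11}$, and let $Y'$ be a neighbor of $Y$. If the trajectory of $Y$ has $\sigma\le-1$ at time $t$, then at that time
\[
|k-K(Z',t)|\le3,\qquad |3(j-j(Y))-G(Z',t)|\le2e^{\sigma/121}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:comp}]
Let $H=CA(\kappa)$ along the trajectory, with $C$ large enough for the estimates below. By \eqref{eq:ode} and \eqref{eq:dom}, if $k_1$ is large there is a constant $M'$, independent of $S_0$, such that $\tilde\sigma=\sigma+M't$ satisfies $\frac d{dt}\tilde\sigma\ge121H$ in the cone. We may assume $M'T\le1$. Going backward from time $t$, we see that $\tilde\sigma\le0$ and that the trajectory lies in the cone on $[0,t]$.

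Put $w=e^{\tilde\sigma/11}\le1$ and $d=|\log z+K(Z',\cdot)|$. On the axis, $2q+g=2\Psi/z$ and $z\p_z(2\Psi/z)=-g$. Thus \eqref{eq:V2} and \eqref{eq:V4} give $\dot d\le H(w+d)$ as long as $d\le2$. On the other hand, $\dot w\ge11Hw$ and $d(0)\le R\le w(0)$. Hence $d\le w$, which proves the first estimate. Using \eqref{eq:V4} again,
\[
\big|\tfrac d{dt}(3j-G)\big|\le Hw^{1/11}\le\tfrac d{dt}w^{1/11},
\]
and integration proves the second.
\end{proof}

\begin{proposition}[Invariance of $\X$]\label{prop:self}
For suitable constants, $\Xi(\cdot,t)=\xi_0\circ\phi(\cdot,t)^{-1}$ satisfies \textup{(X1)--(X4)} for every $t<T$ and every $\xi\in\X$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:self}]
\runinhead{Step 1: Conditions (X2) and (X4).}
The first follows from Lemma \ref{lem:datum} when $C_0\ge C_\gamma$. For the second, $|q|\le CU(S)=8C\dot S$. Hence $r|\Xi|\le C_\gamma e^{S_0+8CS(t)}\le e^{C_1S(t)}$.

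\runinhead{Step 2: Condition (X1).}
Since $M_1T$ is small, particles starting in $k\ge11$ stay in $k\ge10$. Let $\xi_0(Y)\ne0$ and choose a neighbor with $a(Y')\ne0$. Write $\tau'=\tau(Y')$ and $K=K(Z',\cdot)$. Let $t_Y$ be the first time at which $\sigma\ge-1$, or $T$ if there is none.

We claim that $k\le3S$ up to time $t_Y$. If $t_Y=0$, this follows from $Z\ge e^{-2S_0-1}$. Otherwise Lemma \ref{lem:comp} applies. Up to time $\tau'$ we have $K\le2S$. After time $\tau'$ we have $j(Y')\le K(\tau')\le2S(t)$. As long as $K\le5S$, Lemmas \ref{lem:comp} and \ref{lem:axis}(c) then give
\[
K\le j+3\le j(Y)+\tfrac13G+4\le2S+\tfrac13\log U(5S)+6\le\tfrac52S .
\]
The claim follows by continuity. At time $t_Y$ we have $\log\frac1r\le k+2$, and afterward $\log r$ can decrease by at most $M_1T\le1$. Thus $k\le3S+3\le4S$ at all times.

\smallskip
It remains to prove (X3) with a constant $C_\gamma$ that does not depend on $C_0$. Fix $x=\phi(Y,t)$ with $z>0$, and let $k,\sigma$ now denote the coordinates of $x$. By Step 2 we may assume $10\le k\le4S(t)$ and $\sigma\le\frac35\log k$. We have
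\begin{equation}\label{eq:ratio}
\frac{\Xi(x,t)}{h(x)}=\eta(Y)A(j(Y))\iint e^{j(Y)-j(x)}a(Y')\varrho(s_1)\varrho(s_2)\,ds_1ds_2 .
\end{equation}

\runinhead{Step 3: Condition (X3) for $k\le k_2$.}
By Lemma \ref{lem:V}, $q$ and $g$ are bounded independently of $S_0$ wherever the scale variable and the log-slope are bounded above. Let $S_0\to\infty$, so that $T\to0$. Then all logarithmic coordinates change by $o(1)$ between $Y$ and $x$, uniformly in $x$. Likewise $K(Z',\cdot)$ stays bounded and $a(Y')=1+o(1)$. The ratio \eqref{eq:ratio} is therefore $\eta(Y)A(j(Y))(1+o(1))$. Here $\eta(Y)=1$ for $k\ge13$, and
\[
|A(j(Y))-A(k)|\le C_\gamma k^{-1/2}(1+|\sigma|).
\]
Since $\chi(k/S)=1$, this gives (X3) once $S_0$ is large in terms of $k_2$.

\runinhead{Step 4: Returning to a thin cone when $k\ge k_2$.}
Now $\eta(Y)=1$. Write $k(s),\sigma(s),j(s)$ for the coordinates of the trajectory. Let $t_1$ be the last time $s\le t$ with $\sigma(s)\le-\log k$, or $0$ if there is none. We claim that for $s\in[t_1,t]$,
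\begin{equation}\label{eq:back}
|j(s)-j(x)|\le k^{-1/121},\qquad |k(s)-k|\le2\log k,\qquad \log\frac{\min\{S(t),2k\}}{\min\{S(s),2k\}}=O\Big(\frac{\log k}k\Big).
\end{equation}
This is trivial if $t_1=t$. Otherwise go backward from $t$ for as long as
\[
|k(s)-k|\le3\log k,\qquad S(s)\ge k/8,\qquad -\log k\le\sigma(s)\le\tfrac35\log k+1 .
\]
On this interval $q\ge\frac12U(k/8)$, and \eqref{eq:V2} gives $|g|\le CL(k)k^{3/5}\le Ck^{-1/20}q$. Thus $\dot\sigma\ge2q$. The interval has length $O(\log k/U(k))$, and $j$ varies on it by at most $Ck^{-1/20}\log k$. For large $k_2$ this is the first bound in \eqref{eq:back}. The second follows from $0\le j(s)-k(s)\le\frac23|\sigma(s)|+1$, and the third from $\dot S=U(S)/8$. These bounds improve the assumed ones, so the interval extends to $t_1$.

\runinhead{Step 5: Condition (X3) for $k\ge k_2$.}
Fix a neighbor $Y'$. Put $\tau'=\tau(Y')$, $K_1=K(Z',t_1)$ and $G_1=G(Z',t_1)$. We have
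\begin{equation}\label{eq:t1}
K_1=k+O(\log k),\qquad j(x)-j(Y)=\tfrac13G_1+O(k^{-1/121}).
\end{equation}
If $\sigma(t_1)\le-\log k$, this follows from \eqref{eq:back} and Lemma \ref{lem:comp}. Otherwise $t_1=0$, $G_1=0$ and $|\sigma(0)|\le\log k$, so it follows from \eqref{eq:back} alone.

In particular $K_1\le5S(t_1)$, and $G_1=O(\log k)$ by Lemma \ref{lem:axis}(c). Put $\lambda=(\log k+|\sigma|)/k$. Then $j(Y)$, $j(Y')$ and $K_1$ all lie in
\[
[\,k-C_\gamma\log k,\ k(1+C_\gamma\lambda)\,].
\]
By the definition of $\tau$, the number $K(Z',\tau')$ lies between $K_1$ and $j(Y')$, so it is in this interval too. Lemma \ref{lem:axis}(b) and \eqref{eq:back} give
\[
\chi\big(K(Z',\tau')/S(\tau')\big)=\chi(k/S(t))+O(\lambda).
\]
If the left side is nonzero, Lemma \ref{lem:axis}(c) applies between $t_1$ and $\tau'$ and gives $|G(Z',\tau')-G_1|\le C_\gamma\log(1+\lambda)$. Also $A(j(Y))=A(k)(1+O(\lambda))$. Inserting these bounds and \eqref{eq:t1} into \eqref{eq:ratio}, we find
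\[
\Big|\frac{\Xi(x,t)}{h(x)}-A(k)\chi\Big(\frac k{S(t)}\Big)\Big|\le C_\gamma A(k)\big(k^{-1/121}+\lambda\big)(1+\lambda)^{C_\gamma}\le C_\gamma k^{-\delta}e^{3\delta|\sigma|}.
\]
This is (X3), provided $C_0$ was chosen larger than the constants $C_\gamma$ in Steps 1, 3 and 5.
\end{proof}

\section{Euler Blowup}\label{sec:blow}

\begin{proof}[Proof of Theorem \ref{thm:A}]
\runinhead{Step 1: The map $\xi\mapsto\Xi$ is weakly continuous.}
Let $\xi_m\rightharpoonup\xi$ in $\X$. On $[0,T']$ with $T'<T$, the velocities $u_m$ are uniformly bounded and log-Lipschitz. Their integrals over time intervals converge at each point of space. Any uniform limit of trajectories therefore solves the limiting ODE. By uniqueness, the flows and their inverses converge locally uniformly.

By \eqref{eq:V2} and \eqref{eq:V4}, the functions $g_m(0,\cdot,t)$ are bounded and equicontinuous on compact subsets of $z>0$, uniformly in $t<T$. They converge in distributions, since $g=z\p_z(u_z/z)$ on the axis. Hence $K_m\to K$ and $G_m\to G$ locally uniformly in $t<T$. As $K$ is strictly increasing, $\tau_m\to\tau$. It follows that $a_m\to a$ pointwise. When $\tau=T$, we use here that $g_m$ is uniformly bounded while $K_m\le j(Y)$.

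The common majorant \eqref{eq:major} now gives $\xi_{0,m}\to\xi_0$ in $L^2$. The flows preserve volume, so $\Xi_m\to\Xi$ in $L^2(\R^3\times(0,T))$.

\runinhead{Step 2: The fixed point solves Euler.}
By the Schauder--Tychonoff theorem, a continuous map of a nonempty compact convex subset of a locally convex space into itself has a fixed point. Proposition \ref{prop:self} and Step 1 thus give $\xi\in\X$ with $\Xi=\xi$.

This function is transported by its own velocity. Therefore $\omega=-r\xi e_\theta$ solves the vorticity equation in distributions, and $u\in L^\infty_{\rm loc}([0,T);H^1\cap L^\infty)$ solves the Euler equations. By Lemma \ref{lem:datum}, $\omega_0$ satisfies \eqref{eq:mod}, so it generates a classical solution. The usual $L^2$ estimate for the difference of two solutions requires only one of them to be Lipschitz. It shows that the two coincide while both exist. By (X4) and the BKM criterion, $T^*\ge T$.

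\runinhead{Step 3: Blowup and rates.}
Letting $x\to0$ in \eqref{eq:dom} gives $-\p_zu_z(0,t)=2q(0,t)\simeq U(S(t))$, which is unbounded. Thus $T^*=T$. Integration gives $\log\frac1J\simeq S(t)-S_0$. We have already seen that $q\ge-M_1$ and $\log\|\omega\|_{L^\infty}\le C_1S$.

For the lower bound on the vorticity, choose $t'$ with $S(t')=S(t)/2$. Then $t-t'\simeq S(t)/U(S(t))$. By (X3), the particle with $k=S(t')$ and $\sigma=0$ at time $t'$ has $|\omega|\ge c>0$. By \eqref{eq:dom}, it stays in $r\ge z$ and has $q\ge\frac12U(S(t')/2)$ until $k$ falls to $S(t')/2$. Whether or not that happens before time $t$, its $\log r$ gains at least $cS(t)$, and it can subsequently lose at most $M_1T$. Hence $\log\|\omega(t)\|_{L^\infty}\simeq S(t)$ near $T$.

Finally, $T-t=8\int_{S(t)}^\infty dk/U\simeq(\log S(t))^{1-\nu}$, and $\frac1{\nu-1}=\frac4{3\gamma-4}$. This gives the stated rates.
\end{proof}

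\section{Regularity Beyond the H\"older Endpoint}\label{sec:reg}

Let $u$ be a classical solution whose datum satisfies \eqref{eq:H}. We assume no sign condition and no symmetry in $z$. Constants may now depend on the datum and on $L$.

\subsection{The maximal stretch}
The function
\[
\Sigma(t)=\sup\Big\{\log\frac{\phi_r(Y,s)}R:\ R>0,\ s\le t\Big\}
\]
is continuous and nondecreasing on $[0,T^*)$. Since $\omega_\theta/r$ is transported and $|\omega_0|\le CR^\alpha$,
\begin{equation}\label{eq:pt}
\|\omega(t)\|_{L^\infty}\le Ce^{\Sigma(t)},\qquad |\xi(x,t)|\le Ce^{\Sigma(t)}r^{\alpha-1}.
\end{equation}
By the BKM criterion, it suffices to bound $\Sigma$.

Let $S$ be a large number, and abbreviate $L=L(S)$. Let $I$ be a time interval on which $\Sigma\le\alpha S$. The bound on the rearrangement of $\xi$, and its support of fixed volume, give
\begin{equation}\label{eq:L3}
\int_{\{|\xi|\le e^{4S}\}}|\xi|^3dx\le CL^3S .
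\end{equation}
By \eqref{eq:pt}, the domain of integration contains $\{r\ge e^{-2S}\}$.

Fix a trajectory $(\bar r(t),\bar z(t))$ with $\bar r>0$. At each time, place the origin at the point of the axis with height $\bar z(t)$. The variables $k,n$ and the strain $\U(k,t)$ refer to this moving origin. We have $|\U(k)|\le C$ for $k\le0$, since $\|\xi\|_{L^1}$ is conserved. Moreover,
\begin{equation}\label{eq:traj}
\big|\tfrac d{dt}\log\bar r-\U\big(\min\{S,\log\tfrac1{\bar r}\},t\big)\big|\le CL\qquad\text{on }I .
\end{equation}
If $\bar r\ge e^{-S-1}$, this follows from \eqref{eq:B1} and \eqref{eq:B2}. Otherwise, the sources in $|y|\le e^{-S}$ contribute at most $Ce^{\Sigma-\alpha S}\le C$ to $q$, by \eqref{eq:pt}. The remaining sources contribute $\U(S)$ up to an error $CL$, by the expansion in the proof of Lemma \ref{lem:BS}.

\subsection{A moment estimate for the strain}

\begin{proposition}[Square integrability of the strain]\label{prop:mor}
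Put $N=S^{3/4}$. Suppose that $|I|\le1/L$ and that $\bar r\le e^{-a_*}$ on $I$, where $0\le a_*\le S$. Then
\[
\mathcal E:=\sup_{0\le a\le a_*}\int_I\U(a,t)^2dt\le CLN^2 .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:mor}]
For $a\le2N$, \eqref{eq:B1} gives $|\U(a)|\le CNL$, which suffices. Let $2N\le a\le a_*$.

\runinhead{Step 1: The moment.}
Let $\mathbf b=re_r-2ze_z$, and define
\[
\varphi_0(r,z)=\int_0^\infty K_W(e^sr,e^{-2s}z)\,ds,\qquad\text{so that}\qquad \mathbf b\cdot\nabla\varphi_0=-K_W .
\]
Since $\int_0^\infty(e^{2s}r^2+e^{-4s}z^2)^{-5/2}ds\le C(r^2|x|)^{-5/3}$, we have
\begin{equation}\label{eq:W}
|\varphi_0|+r|\p_r\varphi_0|+|x||\p_z\varphi_0|\le CW,\qquad W=(r^2|x|)^{-2/3}.
\end{equation}
Put
\[
\psi(k)=\big(\min\{1,k/N,(a-k)/N\}\big)_+,\qquad \varphi=\varphi_0\,\psi(k)\,(1-n/N)_+,\qquad P(t)=\int\xi\varphi\,dx .
\]
The function $\varphi$ is Lipschitz, is supported in $\Omega=\{0\le k\le a,\ n\le N\}$, and also satisfies \eqref{eq:W}.

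In terms of the polar angle $\vartheta$, the measure $W^{3/2}dx$ equals $2\pi\,dk\,d\vartheta/\sin\vartheta$. The angular integral over $\{n\le N\}$ is at most $CN$. By H\"older's inequality and \eqref{eq:L3}, every axisymmetric $f$ satisfies
\begin{equation}\label{eq:hold}
\int_\Omega|\xi|W|f|\,dx\le CLS^{1/3}N^{2/3}\sup_{|\hat x|=1}\Big(\int_0^a|f(e^{-k}\hat x)|^{3/2}dk\Big)^{2/3}.
\end{equation}
In particular $|P|\le CLSN^{2/3}=CLN^2$.

\runinhead{Step 2: Its derivative.}
On $\Omega$, write the velocity relative to the moving origin as $\U(k)\mathbf b+v$. By \eqref{eq:B2}, $|v_r|\le Cr(L+\mathcal I)$. Applying \eqref{eq:B3} at $x$ and at the trajectory, and using $\bar r\le|x|$, gives $|v_z|\le C|x|L$. Hence \eqref{eq:B4} and \eqref{eq:hold} yield
\[
\Big|\int\xi\,v\cdot\nabla\varphi\,dx\Big|\le CL^2N^2 .
\]

The cutoffs have $\mathbf b$-derivatives bounded by $C/N$, and $n|K_W|\le CW$. Thus $|\mathbf b\cdot\nabla\varphi+K_W\psi|\le CW/N$ on $\Omega$. On $\{0\le k\le a,\ n>N\}$ we have $\int|K_W\xi\,\U|\,dx\le Ce^{-2N}S^2L^2\le CL^2$. Apply \eqref{eq:hold} with $f=\U/N$, and note that $SN^{-1/3}=N$. The transport equation gives
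\[
\Big|\dot P+\int K_W\xi\,\psi\,\U\,dx\Big|\le CL^2N^2+CLN\Big(\frac1S\int_0^{a_*}\U^2dk\Big)^{1/2}.
\]

\runinhead{Step 3: The main term is a square.}
By the definition of $\U$ and by \eqref{eq:B1},
\[
\int K_W\xi\,\psi\,\U\,dx=\int\psi\,\U\,\p_k\U\,dk=\frac1{2N}\Big(\int_{a-N}^a-\int_0^N\Big)\U^2dk\ge\tfrac14\U(a)^2-CL^2N^2 .
\]
We integrate over $I$ and take the supremum in $a$:
\[
\mathcal E\le CLN^2+CL^2N^2|I|+CLN|I|^{1/2}\mathcal E^{1/2}.
\]
Since $\mathcal E$ is finite and $|I|\le1/L$, the result follows.
\end{proof}

\subsection{Proofs of the regularity theorems}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $|I|\le c/L$, and suppose that $\log\bar r$ increases by $N$ within $I$. After shrinking $I$, we may assume that $\bar r$ goes from $e^{-N}\ell$ to $\ell$ and stays between these values. Put $a_*=\min\{S,\log\frac1\ell\}$. By \eqref{eq:traj}, \eqref{eq:B1} and Proposition \ref{prop:mor},
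\[
N\le\int_I|\U(a_*,t)|\,dt+CNL|I|\le C(\sqrt c+c)N .
\]
(If $a_*<0$, we use $|\U(a_*)|\le C$ instead.) This is impossible for a small fixed $c$.

Thus, while $\Sigma\le\alpha S$, it grows by at most $S^{3/4}$ in each time interval of length $c/L(S)$. Its passage from $\alpha S/2$ to $\alpha S$ takes time at least $c'S^{1/4}/L(S)$. Summing over dyadic $S$ gives
\[
\int_1^{1+\Sigma(t)}\frac{dk}{k^{3/4}L(k)}\le C(1+t).
\]
The theorem now follows from \eqref{eq:pt} and the BKM criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose that $T^*<\infty$ and $D=\int_0^{T^*}\|q_-\|_{L^\infty}dt<\infty$. Let $|I|\le cS^{1/3}/L$ with $c\le1$. Put $\lambda=LS^{-1/3}$ and $\bar U(t)=\sup_{a\le S}|\U(a,t)|$. Integrating $\p_k\U^2=2\,\U\,\p_k\U$ gives
\[
\bar U^2\le C+2\int_{\{0\le k\le S\}}|K_W\xi\,\U|\,dx .
\]
The part of the integral where $r|\xi|\le\lambda$ is at most $C\lambda S\bar U$. The part where $n>S$ is at most $CL^2$. On the rest we have $|\xi|\le e^{4S}$, and \eqref{eq:B2} gives $|\U|\le|q|+C(1+n)^CL$. Using $|K_W|\le e^{-2n}|x|^{-2}\le r^{-2}$ and absorbing $C\lambda S\bar U$, we obtain
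\[
\bar U^2\le C\lambda^2S^2+CL^2S+C\int_{\{r|\xi|>\lambda,\ |\xi|\le e^{4S}\}}r^{-2}|\xi||q|\,dx .
\]

We integrate the last term in time using Lagrangian variables. Along a trajectory, $\xi$ is constant and $|q|=\dot r/r+2q_-$. With $\rho=\lambda/|\xi|$, this gives
\[
\int_I\one_{\{r>\rho\}}r^{-2}|q|\,dt\le\big(\tfrac12+2D\big)\rho^{-2}.
\]
By \eqref{eq:L3},
\[
\int_I\bar U^2dt\le C(\lambda^2S^2+L^2S)|I|+C\lambda^{-2}L^3S\le CLS^{5/3}.
\]

By \eqref{eq:traj}, $\log\bar r$ varies on $I$ by at most $C\sqrt c\,S$. For a small fixed $c$, this is less than $\alpha S/4$ for every trajectory. Hence $\Sigma$ needs time at least $cS^{1/3}/L(S)$ to pass from $\alpha S/2$ to $\alpha S$. The sum of these times over dyadic $S$ diverges by hypothesis. So $\Sigma$ is bounded on $[0,T^*)$, which contradicts the BKM criterion.
\end{proof}

\end{document}
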